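\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\botimes}{\mathbin{\bar{\otimes}}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fP}{\mathfrak{P}}
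\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fR}{\mathfrak{R}}

\begin{document}

\title[Optimal Distance Constants]{Optimal Distance Constants for von Neumann
Algebras and the Similarity Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every von Neumann algebra is shown to be hyperreflexive with constant at most
$3$, and every injective one with constant at most $2$. Both bounds are
optimal. The complete hyperreflexivity constant equals $3$ for each
non-injective algebra, and $2$ for each injective algebra with infinite
dimensional commutant. It follows that $\|\pi\|_{cb}\le\|\pi\|^3$ for every
bounded unital homomorphism of a C*-algebra, and that every non-nuclear
C*-algebra has similarity degree exactly $3$.
\subsection*{Keywords} hyperreflexivity, distance constant, similarity
degree, harmonic operator
\end{abstract}
\maketitle

An operator that nearly preserves every invariant subspace of a von Neumann
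algebra ought to lie near the algebra. Hyperreflexivity is the assertion that
this holds with a linear estimate. Christensen \cite{Chr2} tied it to the
derivation problem, and Kirchberg \cite{Ki} showed that the derivation problem
is equivalent to Kadison's similarity problem \cite{Kad}. The size of the
constant matters too, because it reappears as an exponent in the similarity
estimate \cite{P1}.

For a long time the obstacle was a commutant of type II$_1$. A preprint of
OpenAI from September 2026 \cite{OAI} proves Kadison's conjecture and obtains
one hyperreflexivity constant for all von Neumann algebras. Two quantitative
problems remain. One is to find the best such constant. The other concerns
Pisier's similarity degree \cite{P1}, the least exponent $d$ in an estimate
$\|\pi\|_{cb}\le K\|\pi\|^d$. The values $1$, $2$ and $3$ occur for
C*-algebras, and it has been open whether any larger value does.

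We solve both problems: the best constant is $3$, and the degree never exceeds
$3$. Our proof does not use \cite{OAI}, so it also gives a proof of the
similarity theorem. We know that preprint only through its abstract, which
assigns no value to the constant, and so we cannot compare methods.

The starting point is an idea of Davidson and Levene
\cite[Proposition~6.9 and Remark~6.10]{DL}. They average an operator over
unitaries with two point spectrum, which costs only twice the quantity measured
by invariant subspaces. In their setting the average is an infinite ampliation,
for which the distance formula is exact, and the total is $2+1$. A finite
commutant has no room for an infinite ampliation. We show that an operator which
is harmonic for a random walk on the unitary group serves equally well, and that
one can still reach it by averaging over unitaries with two point spectrum.

\section{Background and Statements}

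Throughout, $\fM\subset\cB(\cH)$ is a von Neumann algebra containing $I$, and
$\fN=\fM'$. No separability is assumed. For $T\in\cB(\cH)$ put
\[
 \beta(T)=\beta_\fM(T)=\sup\{\|P^\perp TP\| : P \text{ a projection in }\fN\}.
\]
The \textit{distance constant} $\kappa_\fM$ is the least $\kappa$ such that
$\dist(T,\fM)\le\kappa\beta(T)$ for all $T$. The \textit{complete} constant
$\kappa^c_\fM$ is the distance constant of $\fM\botimes\cB(\ell^2)$.

A \textit{symmetry} is a self-adjoint unitary, that is, an operator $s=2P-I$.
Since $\|T-sTs\|=2\max\{\|P^\perp TP\|,\|PTP^\perp\|\}$, we have
\begin{equation}\label{E:sym}
 2\beta(T)=\sup\{\|T-sTs\| : s\text{ a symmetry in }\fN\}.
\end{equation}
We also write $T$ for the diagonal operator $T\oplus\dots\oplus T$ when the
size is clear. Let $\delta_T(x)=[T,x]=Tx-xT$. For a von Neumann algebra $\fP$,
the norm of $\delta_T$ on $M_d(\fP)$ is
\[
 \|\delta_T\|_{d,\fP}=\sup\{\|X^*TX-T\| : X\in M_d(\fP)\text{ unitary}\}
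\]
by the Russo--Dye theorem. We use the formula of Arveson and Christensen
(see \cite{Chr1,Chr2}, or the duality argument in \cite[Remark~6.10]{DL}):
\begin{equation}\label{E:cb}
 \dist(T,\fP')=\tfrac12\sup_{d\ge1}\|\delta_T\|_{d,\fP}.
\end{equation}

The classical results cover three kinds of algebra.

\smallskip\noindent
\textbf{V1.} If $\fM$ is injective then $\kappa_\fM\le4$ \cite{Chr1}. The bound
$2$ is known when $\fM$ or $\fN$ is abelian (see \cite{Ros}). For the scalars on
an infinite dimensional space, $1.03\le\kappa^c_{\bC I}\le2$ \cite{DL}.

\smallskip\noindent
\textbf{V2.} If $\fN$ is properly infinite then $\kappa_\fM\le3$
(\cite{Ber}, \cite[Remark~6.10]{DL}).

\smallskip\noindent
\textbf{V3.} If $\fN$ is a II$_1$ factor with property $\Gamma$, then $\fN$ has
similarity degree $3$ and $\fM$ is hyperreflexive \cite{Chr3}.

\smallskip
Our main results are the following.

\begin{thm}\label{T:main}
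Every von Neumann algebra $\fM$ satisfies $\kappa_\fM\le3$. If $\fM$ is
injective, then $\kappa_\fM\le2$.
\end{thm}

\begin{thm}\label{T:exact}
If $\fM$ is not injective, then $\kappa^c_\fM=3$. If $\fM$ is injective and
$\fM'$ is infinite dimensional, then $\kappa^c_\fM=2$.
\end{thm}

The first is proved in section~\ref{S:reduce} and the second in
section~\ref{S:exact}. Section~\ref{S:sim} contains the application to
similarity. The lower bounds in Theorem~\ref{T:exact} adapt Pisier's work on
C*-algebras of small similarity degree \cite{P1,P2}. The main new step is the
upper bound for type II$_1$ commutants.

\section{Averaging over Symmetries}

Let $\cC(T)$ be the weak-$*$ closed convex hull of the operators $sTs$, where
$s$ runs over the symmetries of $\fN$. It is weak-$*$ compact. By
\eqref{E:sym},
\begin{equation}\label{E:hull}
 \|T-S\|\le2\beta(T)\quad\text{for all } S\in\cC(T).
\end{equation}
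The seminorm $\beta$ is weak-$*$ lower semicontinuous, and is invariant under
conjugation by unitaries of $\fN$. Hence $\beta(S)\le\beta(T)$ whenever $S$ is
a weak-$*$ limit of averages of such conjugates of $T$. Our goal is to find
$S\in\cC(T)$ with $\dist(S,\fM)\le\beta(T)$.

\begin{lem}\label{L:sum}
Suppose that $\fN=\fN_1\oplus\dots\oplus\fN_r$, and let $T_i$ be the
corresponding diagonal blocks of $T$. If $S_i\in\cC(T_i)$, computed in $\fN_i$,
then $S_1\oplus\dots\oplus S_r\in\cC(T)$.
\end{lem}

\begin{proof}
Given symmetries $s_i\in\fN_i$, average $sTs$ over the $2^r$ symmetries
$s=\pm s_1\oplus\dots\oplus\pm s_r$. The result is $\bigoplus s_iT_is_i$. Now
take convex combinations and limits in one summand at a time.
\end{proof}

\begin{prop}\label{P:inj}
If $\fR$ is an injective unital von Neumann subalgebra of $\fN$, then $\cC(T)$
meets $\fR'$.
\end{prop}

\begin{proof}
First let $\fR=M_n$ with $n\ge2$. Choose a random symmetry $s\in M_n$ whose law
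is invariant under unitary conjugation and which has $\bE(\Tr s)^2=1$. For odd
$n$, take $\Tr s=1$. For even $n$, take $s=I$ with probability $n^{-2}$, and
$\Tr s=0$ otherwise. By Schur's lemma, the unital map $\Psi(Y)=\bE\,sYs$ acts as
a scalar $\lambda$ on the matrices of trace zero. The trace of $\Psi$ as a
linear map is $1+(n^2-1)\lambda=\bE(\Tr s)^2=1$, so $\lambda=0$. Thus $\Psi$
takes scalar values, and $\bE\,sTs\in M_n'$. Lemma~\ref{L:sum}, applied to $\fR$
in place of $\fN$, extends the conclusion to all finite dimensional $\fR$.

In general, every finite subset of $\fR$ can be approximated $*$-strongly from
a finite dimensional unital $*$-subalgebra \cite{Co,El}. So there is a net of
such subalgebras $\fB_\iota$ such that each $x\in\fR$ is the $*$-strong limit of
some $x_\iota\in\fB_\iota$. Pick $S_\iota\in\cC(T)\cap\fB_\iota'$. Then
$[S_\iota,x]=[S_\iota,x-x_\iota]$ tends weakly to $0$. Any weak-$*$ cluster
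point of $(S_\iota)$ therefore commutes with $\fR$.
\end{proof}

\begin{lem}\label{L:absorb}
Suppose that $\cH=\cK\otimes\cH_0$ and $\fN=\cB(\cK)\botimes\fN_0$, where
$\dim\cK\ge2k$. Then $\|\delta_{S_0}\|_{k,\fN_0}\le2\beta(I\otimes S_0)$ for
every $S_0\in\cB(\cH_0)$.
\end{lem}

\begin{proof}
For a unitary $X\in M_k(\fN_0)$, apply \eqref{E:sym} to the symmetry
$\left[\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right]\oplus I$.
\end{proof}

The next corollary is the argument of \cite[Remark~6.10]{DL}.

\begin{cor}\label{C:infinite}
If $\fN$ is properly infinite, then some $S\in\cC(T)$ satisfies
$\dist(S,\fM)\le\beta(T)$.
\end{cor}

\begin{proof}
Write $\fN=\cB(\ell^2)\botimes\fN_0$, so that $\fM=\bC I\otimes\fN_0'$.
Proposition~\ref{P:inj} gives $S=I\otimes S_0\in\cC(T)$. By \eqref{E:cb} and
Lemma~\ref{L:absorb}, $\dist(S_0,\fN_0')\le\beta(S)\le\beta(T)$.
\end{proof}

For type II$_1$ we shall average over long products of unitaries, which do not
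have two point spectrum. Placing them off the diagonal of a large matrix repairs
this at little cost.

\begin{lem}\label{L:match}
Let $\fN=M_{2k}\otimes\fN_0$, write $T=[T_{ab}]$, and put
$T_0=\frac1{2k}\sum_aT_{aa}$. Let $z$ be a random unitary in $\fN_0$ which takes
finitely many values and has the same law as $z^*$. Then
$I\otimes\bE\,z^*T_0z$ lies within $\|T\|/k$ of $\cC(T)$.
\end{lem}

\begin{proof}
Split $\{1,\dots,2k\}$ into pairs $a<b$ uniformly at random, and give each pair
a uniformly distributed phase $\lambda_{ab}$. Make all these choices
independently of each other and of $z$. Then
\[
 s=\sum_{\text{pairs}}\big(\lambda_{ab}\,e_{ab}\otimes z
   +\overline{\lambda_{ab}}\,e_{ba}\otimes z^*\big)
\]
is a symmetry. Each off-diagonal entry of $sTs$ carries either two independent
phases or the square of one phase, so it has mean zero. The $a$th diagonal entry
is $zT_{bb}z^*$ or $z^*T_{bb}z$, where $b$ is the partner of $a$. Its mean is
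$\bE\,z^*T_a'z$, where $T_a'=\frac1{2k-1}\sum_{b\ne a}T_{bb}$. Finally,
$T_a'-T_0=\frac1{2k}(T_a'-T_{aa})$ has norm at most $\|T\|/k$.
\end{proof}

\section{Harmonic Operators}\label{S:harm}

Let $\cU$ be a finite set of unitaries which contains $I$ and is closed under
adjoints. Assume that $\fP=\cU''$ is a finite von Neumann algebra, and let $E$
be its centre valued trace. Define
\[
 \Theta(Y)=\frac1{|\cU|}\sum_{u\in\cU}u^*Yu\quad\text{for } Y\in\cB(\cH).
\]
An operator $S$ is \textit{harmonic} if $\Theta(S)=S$. Such operators make up
the noncommutative Poisson boundary of Izumi \cite{Iz}. See \cite{DP} for the
case of II$_1$ factors and \cite{Zh} for a recent application. The two lemmas
below use standard arguments from that subject.

Let $u_1,u_2,\dots$ be independent and uniformly distributed in $\cU$, and put
$z_n=u_n\cdots u_1$. Then $\bE\,z_n^*Yz_n=\Theta^n(Y)$, and $z_n^*$ has the same
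law as $z_n$. For a random vector $\zeta$, write
$\|\zeta\|_{L^2}=(\bE\|\zeta\|^2)^{1/2}$.

\begin{lem}\label{L:mix}
For $x\in\fP$, the sequence $\Theta^n(x)$ converges strongly to $E(x)$.
\end{lem}

\begin{proof}
Let $\tau$ be a normal tracial state. On $L^2(\fP,\tau)$, the map $\Theta$ is a
self-adjoint contraction. Since $I\in\cU$, its spectrum omits $-1$. So its
powers converge strongly to the projection onto its fixed vectors. By strict
convexity, a fixed vector commutes with $\cU$, and hence with $\fP$. The
projection onto these central vectors is induced by $E$. The lemma follows
because the seminorms $\|\cdot\|_{2,\tau}$ determine the strong topology on
bounded subsets of $\fP$.
\end{proof}

Far along the walk, a harmonic operator behaves as if it commuted with $\fP$.

\begin{lem}\label{L:commute}
If $S$ is harmonic, $x\in\fP$ and $\zeta\in\cH$, then
$\lim_n\|[S,x]z_n\zeta\|_{L^2}=0$.
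\end{lem}

\begin{proof}
Put $S_n=z_n^*Sz_n$. Harmonicity says that $(S_n\zeta)$ is a martingale. It is
bounded and has orthogonal increments, so it is Cauchy in $L^2$.

Let $w$ be a product of $m$ elements of $\cU$. With probability at least
$|\cU|^{-m}$, independently of $z_n$, we have $z_{n+m}=wz_n$. On this event
$(S_{n+m}-S_n)\zeta=z_n^*w^*[S,w]z_n\zeta$. Therefore
\[
 \|[S,w]z_n\zeta\|_{L^2}^2\le|\cU|^m\|(S_{n+m}-S_n)\zeta\|_{L^2}^2\to0 .
\]
So the lemma holds on the $*$-algebra $\fP_0$ spanned by these products.

Now let $\|x\|\le1$ and $\ep>0$. Fix $l$ with $\|(S_n-S_l)\zeta\|_{L^2}<\ep$
for all $n\ge l$. Let $y=x-x_0$, where $x_0$ is in the unit ball of $\fP_0$.
Since $Sz_n=z_nS_n$,
\[
 \|[S,y]z_n\zeta\|_{L^2}\le\|S\|\,\|yz_n\zeta\|_{L^2}
   +\|yz_nS_l\zeta\|_{L^2}+2\ep .
\]
We have $z_nS_l\zeta=u_n\cdots u_{l+1}Sz_l\zeta$. So by Lemma~\ref{L:mix}, the
squares of the two $L^2$ norms on the right converge to
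\[
 \ip{E(y^*y)\zeta,\zeta}\quad\text{and}\quad
 \bE\ip{E(y^*y)Sz_l\zeta,Sz_l\zeta}.
\]
Only finitely many vectors occur here, and $E$ is normal. By Kaplansky's
density theorem we may choose $x_0$ to make both limits as small as we wish.
Hence $\limsup_n\|[S,x]z_n\zeta\|_{L^2}\le2\ep$.
\end{proof}

\section{Reducing the Matrix Size}\label{S:reduce}

We keep the notation of section~\ref{S:harm}. The plan is to turn a
$d\times d$ unitary matrix into one of size $d-1$ by feeding one output back
into one input through $z_n$. For a harmonic operator, this loses only
$O(d^{-2})$ in the norm of the commutator. These losses are summable.

\begin{lem}\label{L:dense}
If $d\ge3$, the unitaries in $M_d(\fP)$ all of whose entries have norm less than
$1$ are norm dense in the unitary group.
\end{lem}

\begin{proof}
The condition on each entry is open, so it suffices to treat one entry $X_{ij}$.
Let $e_1,\dots,e_d$ be the standard columns over $\fP$, and let $w=Xe_j$. The
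projections $e_ie_i^*$ and $ww^*$ have centre valued trace $1/d$ in $M_d(\fP)$.
The complement of their join has trace at least $1-2/d\ge1/d$. By comparison,
there is a column $v$ over $\fP$ with $v^*v=I$ and $v^*e_i=v^*w=0$. The unitary
$U_t=\exp t(vw^*-wv^*)$ sends $w$ to $(\cos t)w+(\sin t)v$. Thus
$(U_tX)_{ij}=(\cos t)X_{ij}$, and we let $t$ be small and positive.
\end{proof}

The matrix $X'$ in the next lemma is a value of Liv\v{s}ic's characteristic
function. For scalar matrices, Neretin \cite{Ne} uses it to map $U(d)$ onto
$U(d-1)$.

\begin{lem}\label{L:feedback}
Let $X=\left[\begin{smallmatrix}A&B\\C&\alpha\end{smallmatrix}\right]$ be a
unitary in $M_d(\fP)$, where $\alpha\in\fP$ and $\|\alpha\|<1$. For a unitary
$z\in\fP$, put
\[
 g=Bz(I-\alpha z)^{-1},\qquad f=C^*z^*(I-\alpha^*z^*)^{-1},\qquad X'=A+gC .
\]
Then $X'$ is a unitary in $M_{d-1}(\fP)$. The operators
$L=\begin{bmatrix}I&f\end{bmatrix}$ and $R=\begin{bmatrix}I&g\end{bmatrix}$
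from $\cH^d$ to $\cH^{d-1}$ satisfy $X'L=RX$.
\end{lem}

\begin{proof}
For $\xi\in\cH^{d-1}$, let $\zeta=(I-\alpha z)^{-1}C\xi$. Then
$X(\xi,z\zeta)=(X'\xi,\zeta)$, so $\|X'\xi\|=\|\xi\|$. An isometry in a finite
algebra is unitary.

It remains to show that $X'f=B+g\alpha$. Since $g=B(I-z\alpha)^{-1}z$, the right
side equals $B(I-z\alpha)^{-1}$. From $XX^*=I$ we get $AC^*=-B\alpha^*$ and
$CC^*=I-\alpha\alpha^*$. Hence
\[
 X'C^*=-B\alpha^*+B(I-z\alpha)^{-1}z(I-\alpha\alpha^*)
      =B(I-z\alpha)^{-1}(z-\alpha^*).
\]
As $f=C^*(z-\alpha^*)^{-1}$, this is the required identity.
\end{proof}

\begin{lem}\label{L:loss}
Let $S$ be harmonic. Let $B$ be a column of length $d-1$ over $\fP$, and let
$\alpha\in\fP$ satisfy $\|\alpha\|<1$ and $B^*B+\alpha^*\alpha=I$. Define $g$
and $R$ as above with $z=\lambda z_n$, where $\lambda$ is an independent
uniformly distributed phase. Then for $\eta=(\eta_1,\eta_2)$ and
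$\eta'=(\eta_1',\eta_2')$ in $\cH^{d-1}\oplus\cH$, we have
$\|R\eta\|_{L^2}=\|\eta\|$ and
\begin{multline*}
 \limsup_{n\to\infty}\big|\bE\ip{SR\eta,R\eta'}-\ip{S\eta,\eta'}\big|\\
 \le\|S\|\big(\ip{E(\alpha^*\alpha)\eta_2,\eta_2}
   +\ip{E(\alpha^*\alpha)\eta_2',\eta_2'}\big).
\end{multline*}
\end{lem}

\begin{proof}
Put $v=\alpha z_n$ and $g_m=Bz_nv^m$, so that $g=\sum_{m\ge0}\lambda^{m+1}g_m$.
Since $g_m^*g_m=(v^m)^*v^m-(v^{m+1})^*v^{m+1}$,
\[
 \sum_{m\ge0}g_m^*g_m=I\quad\text{and}\quad\sum_{m\ge1}g_m^*g_m=v^*v .
\]
Integration in $\lambda$ gives
\[
 \bE\ip{SR\eta,R\eta'}=\ip{S\eta_1,\eta_1'}
  +\sum_{m\ge0}\bE\ip{Sg_m\eta_2,g_m\eta_2'} .
\]
Taking $I$ in place of $S$ shows that $\|R\eta\|_{L^2}=\|\eta\|$. In general,
the terms with $m\ge1$ contribute at most
$\|S\|\,\|v\eta_2\|_{L^2}\|v\eta_2'\|_{L^2}$ in absolute value.

For the term $m=0$, use the identity
\[
 B^*SB=S-\alpha^*S\alpha+B^*(SB-BS)+\alpha^*(S\alpha-\alpha S).
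\]
Neither $B$ nor $\alpha$ depends on $n$. So Lemma~\ref{L:commute} and the
equality $\bE\,z_n^*Sz_n=S$ yield
\[
 \bE\ip{Sg_0\eta_2,g_0\eta_2'}
 =\ip{S\eta_2,\eta_2'}-\bE\ip{Sv\eta_2,v\eta_2'}+o(1).
\]
The total error is thus at most
$2\|S\|\,\|v\eta_2\|_{L^2}\|v\eta_2'\|_{L^2}+o(1)$. By Lemma~\ref{L:mix},
\[
 \|v\eta_2\|_{L^2}^2=\ip{\Theta^n(\alpha^*\alpha)\eta_2,\eta_2}
 \to\ip{E(\alpha^*\alpha)\eta_2,\eta_2},
\]
and likewise for $\eta_2'$. The inequality $2ab\le a^2+b^2$ finishes the proof.
\end{proof}

\begin{thm}\label{T:harm}
If $S$ is harmonic and $d\ge3$, then
\[
 \|\delta_S\|_{d,\fP}\le\|\delta_S\|_{d-1,\fP}+4\|S\|/d^2 .
\]
Consequently, for every $k\ge2$,
\[
 \dist(S,\fP')\le\tfrac12\|\delta_S\|_{k,\fP}+2\|S\|/k .
\]
\end{thm}

\begin{proof}
Let $X\in M_d(\fP)$ be unitary. By Lemma~\ref{L:dense}, we may assume that all
its entries have norm less than $1$. Take unit vectors $\xi,\xi'\in\cH^d$, and
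put $\eta=X\xi$ and $\eta'=X\xi'$.

Fix a pair $(i,j)$. Scalar permutation matrices commute with $S$, so we may move
$\alpha=X_{ij}$ to the lower right corner. Apply Lemma~\ref{L:feedback} with
$z=\lambda z_n$. Since $R\eta=X'L\xi$ and $R\eta'=X'L\xi'$,
\[
 \ip{SR\eta,R\eta'}-\ip{SL\xi,L\xi'}=\ip{(X'^*SX'-S)L\xi,L\xi'} .
\]
Lemma~\ref{L:loss} applies to $R$. It also applies to $L$, with
$(C^*,\alpha^*)$ in place of $(B,\alpha)$, because $z^*$ has the same law as
$z$. In particular $\|L\xi\|_{L^2}=\|L\xi'\|_{L^2}=1$. So the expectation of the
right side has modulus at most $\|\delta_S\|_{d-1,\fP}$. Letting $n\to\infty$,
we obtain
\[
 |\ip{(X^*SX-S)\xi,\xi'}|\le\|\delta_S\|_{d-1,\fP}+\|S\|\,\Delta_{ij}.
\]
Here, with $h_{ij}=E(X_{ij}^*X_{ij})=E(X_{ij}X_{ij}^*)$,
\[
 \Delta_{ij}=\ip{h_{ij}\eta_i,\eta_i}+\ip{h_{ij}\eta_i',\eta_i'}
   +\ip{h_{ij}\xi_j,\xi_j}+\ip{h_{ij}\xi_j',\xi_j'} .
\]
As $X$ is unitary, $\sum_ih_{ij}=I$ and $\sum_jh_{ij}=I$. Thus
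$\sum_{i,j}\Delta_{ij}=4$, and some $\Delta_{ij}$ is at most $4/d^2$. This
proves the first assertion. The second follows from \eqref{E:cb} and
$\sum_{d>k}d^{-2}<1/k$.
\end{proof}

\begin{prop}\label{P:II1}
If $\fN$ is of type {\rm II}$_1$, then some $S\in\cC(T)$ satisfies
$\dist(S,\fM)\le\beta(T)$.
\end{prop}

\begin{proof}
Fix $k\ge2$, write $\fN=M_{2k}\otimes\fN_0$, and let $T_0$ be as in
Lemma~\ref{L:match}. Let $\cU$ be a finite set of unitaries in $\fN_0$ which
contains $I$ and is closed under adjoints. Then $\cU''$ is finite. Take a
weak-$*$ cluster point $S_\cU$ of the means $\frac1N\sum_{n=1}^N\Theta^n(T_0)$.
It is harmonic, and $\|S_\cU\|\le\|T\|$.

Each of these means has the form $\bE\,z^*T_0z$ required in
Lemma~\ref{L:match}. The operators within $\|T\|/k$ of $\cC(T)$ form a weak-$*$
compact set, so $I\otimes S_\cU$ is one of them. Moreover $I\otimes T_0$ is an
average of unitary conjugates of $T$, whence $\beta(I\otimes S_\cU)\le\beta(T)$.
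Lemma~\ref{L:absorb} and Theorem~\ref{T:harm} now provide $Y_\cU\in\cU'$ with
\[
 \|S_\cU-Y_\cU\|\le\beta(T)+2\|T\|/k .
\]
Direct the sets $\cU$ by inclusion. A weak-$*$ cluster point of $(S_\cU,Y_\cU)$
has its second coordinate in $\fN_0'$. Therefore $\cC(T)$ contains an operator
within $\beta(T)+3\|T\|/k$ of $\fM=\bC I\otimes\fN_0'$. The distance to $\fM$ is
weak-$*$ lower semicontinuous and $\cC(T)$ is compact, so we may let
$k\to\infty$.
\end{proof}

\subsection*{Proof of Theorem~\ref{T:main}}
If $\fM$ is injective then so is $\fN$. By Proposition~\ref{P:inj}, $\cC(T)$
meets $\fM$, and \eqref{E:hull} gives $\dist(T,\fM)\le2\beta(T)$.

In general, split $\fN$ into its finite type I, properly infinite and type
II$_1$ summands. The first is injective. Apply Proposition~\ref{P:inj},
Corollary~\ref{C:infinite} and Proposition~\ref{P:II1} to the three diagonal
blocks of $T$. The value of $\beta$ on each block is at most $\beta(T)$. So
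Lemma~\ref{L:sum} yields $S\in\cC(T)$ with $\dist(S,\fM)\le\beta(T)$. Then
\[
 \dist(T,\fM)\le\|T-S\|+\dist(S,\fM)\le3\beta(T). \tag*{\qedsymbol}
\]

\section{The Similarity Degree}\label{S:sim}

The passage from distance estimates to similarity estimates is due to Kirchberg
\cite{Ki} and Pisier \cite{P1}. We prove it in the form that will also be needed
in section~\ref{S:exact}.

\begin{lem}\label{L:exp}
Suppose that $\kappa_\fM\le\kappa$. Let $G$ be invertible, with
$\|GxG^{-1}\|\le c\|x\|$ for all $x\in\fN$. Then there is a positive invertible
$D\in\fM$ such that $c^{-\kappa}D\le G^*G\le c^\kappa D$.
\end{lem}

\begin{proof}
Put $A=G^*G$, so that $u^*Au\le c^2A$ for every unitary $u\in\fN$. By weak-$*$
compactness, there is a least $r\ge0$ such that $e^{-r}D\le A\le e^rD$ for some
positive $D\in\fM$. We must show that $r\le\kappa\log c$. After replacing $A$ by
$D^{-1/2}AD^{-1/2}$, we may assume that $D=I$. Then $A=e^{2T}$ with $T=T^*$ and
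$\|T\|\le r/2$. The logarithm is operator monotone, so $u^*Tu\le T+\log c$ for
every unitary $u\in\fN$. By \eqref{E:sym}, $2\beta(T)\le\log c$. It therefore
suffices to show that $\dist(T,\fM)\ge r/2$.

Suppose instead that $\|T-T_1\|=r/2-\gamma$, where $T_1=T_1^*\in\fM$ and
$\gamma>0$. Put $Y=r/2-T$ and $t=(1-e^{-2r})/r$. Then $0\le Y\le r$ and
$T_1\ge\gamma-Y$. Convexity of the exponential gives
$e^{-r}A=e^{-2Y}\le I-tY$. Hence
\[
 e^{tT_1}\ge I+tT_1\ge e^{-r}A+t\gamma\ge(1+t\gamma)e^{-r}A .
\]
The same argument for $-T$ and $-T_1$ gives
$e^{-tT_1}\ge(1+t\gamma)e^{-r}A^{-1}$. So the choice $D=e^{tT_1}$ improves $r$
to $r-\log(1+t\gamma)$, a contradiction.
\end{proof}

We need two theorems of Haagerup \cite{H1}. A bounded unital homomorphism of a
C*-algebra into $\cB(\cH)$ is similar to a $*$-homomorphism if it has a cyclic
vector, and also if it is completely bounded.

\begin{thm}\label{T:sim}
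Let $\pi:\cA\to\cB(\cH)$ be a bounded unital homomorphism of a unital
C*-algebra. There is an invertible $F$ with $\|F\|\,\|F^{-1}\|\le\|\pi\|^3$ such
that $F^{-1}\pi(\cdot)F$ is a $*$-homomorphism. In particular,
$\|\pi\|_{cb}\le\|\pi\|^3$.
\end{thm}

\begin{proof}
Suppose first that $\pi=G\rho(\cdot)G^{-1}$ for a $*$-homomorphism $\rho$. Let
$\fN=\rho(\cA)''$. By Kaplansky's density theorem, $G$ satisfies the hypothesis
of Lemma~\ref{L:exp} with $c=\|\pi\|$. Theorem~\ref{T:main} allows $\kappa=3$,
and $F=GD^{-1/2}$ has the required properties.

In general, given $\xi_1,\dots,\xi_n\in\cH$, let $\pi_0$ be the restriction of
$\pi$ to the invariant subspace which they generate. The bounded homomorphism
$\mathrm{id}\otimes\pi_0$ of $M_n(\cA)$ has the cyclic vector
$(\xi_1,\dots,\xi_n)$. So it is completely bounded, and hence so is $\pi_0$.
Thus $\pi_0$ is similar to a $*$-homomorphism, and the first paragraph gives
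$\|\pi_0\|_{cb}\le\|\pi\|^3$. As the vectors were arbitrary,
$\|\pi\|_{cb}\le\|\pi\|^3$. Now the first paragraph applies to $\pi$ itself.
\end{proof}

The similarity degree $d(\cA)$ is the infimum of the exponents $d\ge1$ for which
some $K$ satisfies $\|\pi\|_{cb}\le K\|\pi\|^d$ for all such $\pi$. Pisier
proved that it equals the factorization length of $\cA$ \cite{P1}. He also
proved that $d(\cA)<3$ forces $\cA$ to be nuclear, and that an infinite
dimensional nuclear C*-algebra has degree $2$ \cite{P2}. Finite dimensional
algebras have degree $1$. Theorem~\ref{T:sim} completes the list.

\begin{cor}\label{C:degree}
The similarity degree of a unital C*-algebra is $1$ if it is finite dimensional,
$2$ if it is infinite dimensional and nuclear, and $3$ if it is not nuclear.
\end{cor}

\section{Complete Distance Constants}\label{S:exact}

The algebra $\fM\botimes\cB(\ell^2)$ is injective exactly when $\fM$ is. So
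Theorem~\ref{T:main} supplies the upper bounds in Theorem~\ref{T:exact}. For the
lower bounds, we replace $\fM$ by $\fM\botimes\cB(\ell^2)$ and write $\kappa$
for its distance constant. Then $\fM\otimes\cB(\cK)$ has constant $\kappa$ for
every finite dimensional $\cK$. We regard $\fN$ as acting on $\cH\otimes\cK$,
and test Lemma~\ref{L:exp} on suitable operators $G$.

Let $\gamma_1,\dots,\gamma_n$ be anticommuting real symmetries on
$\cK=\bC^{2^n}$, given by the usual tensor products of Pauli matrices. If
$y=\sum\lambda_i\gamma_i$, then $y^*y+yy^*=2\sum|\lambda_i|^2$. Expanding in an
orthonormal basis of $\cH$, we obtain for $h_1,\dots,h_n\in\cH$ that
\begin{equation}\label{E:cliff}
 \Big\|\sum_ih_i\otimes\gamma_i:\cK\to\cH\otimes\cK\Big\|^2
 \le2\sum_i\|h_i\|^2 .
\end{equation}

\begin{prop}\label{P:two}
If $\fN$ is infinite dimensional, then $\kappa\ge2$.
\end{prop}

\begin{proof}
Let $n\ge2$. Choose orthogonal non-zero projections $p_1,\dots,p_{2n}$ in $\fN$
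and unit vectors $e_i=p_ie_i$. Put $\gamma_{n+i}=-\gamma_i$, and define
\[
 W=(2n)^{-1/2}\sum_{i=1}^{2n}e_i\otimes I,\qquad
 V=(2n)^{-1/2}\sum_{i=1}^{2n}e_i\otimes\gamma_i .
\]
These are isometries with $V^*W=0$. Let $c=\sqrt{n/2}$, and let $x$ be a
contraction in $\fN$. Then $V^*xW=\frac1{2n}\sum\lambda_i\gamma_i$, where
$\sum|\lambda_i|^2\le2n$. So $\|V^*xW\|\le1/c$.

Put $G=cVV^*+(I-VV^*-WW^*)+c^{-1}WW^*$. In this decomposition, each of the nine
blocks of $GxG^{-1}$ has norm at most $c$. Thus $\|GxG^{-1}\|\le3c$. The
operator $D$ of Lemma~\ref{L:exp} satisfies
\[
 \|D^{-1/2}V\|\,\|D^{1/2}W\|\le(3c)^\kappa c^{-2}.
\]
On the other hand, the contraction $X=\sum p_i\otimes I\otimes\gamma_i$ commutes
with $D\otimes I$. Also
$(V\otimes I)^*X(W\otimes I)=\frac1{2n}\sum\gamma_i\otimes\gamma_i$, which has
norm $1$ because each summand fixes the maximally entangled vector. Hence
$1\le(3c)^\kappa c^{-2}$. Let $n\to\infty$.
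\end{proof}

For non-injective algebras, a row and column decomposition allows one more
factor of $c$. The next lemma is due to Pisier \cite{P3}, and such
decompositions also underlie \cite{P2}. Recall that
$\|\sum x_i\otimes\overline{x_i}\|$ is the norm of $Y\mapsto\sum x_iYx_i^*$ on
the Hilbert--Schmidt operators.

\begin{lem}\label{L:rowcol}
If $x_1,\dots,x_n\in\cB(\cH)$ and $\|\sum x_i\otimes\overline{x_i}\|\le M$, then
$x_i=a_i+b_i$ for operators satisfying $\|\sum a_ia_i^*\|\le M$ and
$\|\sum b_i^*b_i\|\le M$.
\end{lem}

\begin{proof}
For finite rank operators $t_i$, put $h=(\sum t_it_i^*)^{1/2}$ and
$k=(\sum t_i^*t_i)^{1/2}$. Let $s_i=h^{-1/4}t_ik^{-1/4}$, with inverses taken on
the supports. By the Cauchy--Schwarz inequality,
\[
 \sum\|s_i\|_2^2=\sum\ip{h^{-1/2}t_i,t_ik^{-1/2}}\le(\Tr h\,\Tr k)^{1/2}.
\]
Also
\[
 \sum\|k^{1/4}x_ih^{1/4}\|_2^2=\sum\Tr(x_ih^{1/2}x_i^*k^{1/2})
 \le M(\Tr h\,\Tr k)^{1/2}.
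\]
Therefore $|\sum\Tr(x_it_i)|\le M^{1/2}\max\{\Tr h,\Tr k\}$. Now $\Tr k$ and
$\Tr h$ are the trace norms of the column and the row with entries $t_i$. The
Hahn--Banach theorem gives the decomposition.
\end{proof}

We use Haagerup's criterion \cite[Lemma~2.2]{H2}. It says that a finite von
Neumann algebra is injective if $\|\sum_{i=1}^npu_i\otimes\overline{pu_i}\|=n$
for all unitaries $u_1,\dots,u_n$ and all non-zero central projections $p$.

Suppose that $\fM$ is not injective. Cutting down by a central projection does
not increase $\kappa$ \cite[Lemma~6.2]{DL}. So we may assume that $\fM$ has no
injective summand, and that it is semifinite or of type III.

\begin{lem}\label{L:corner}
Under these assumptions, $\fM$ contains a finite von Neumann algebra $\fQ$,
possibly with a smaller unit $p$, having the following properties.
\begin{enumerate}
\item For every $\theta>0$ there are unitaries $u_1,\dots,u_n$ of $\fQ$ with
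$\|\sum u_i\otimes\overline{u_i}\|\le\theta n$.
\item There is a net of vector states $\omega_\iota$ on $\fM$ which converges
pointwise on $\fQ$ to a tracial state $\tau$, and such that
$\|\omega_\iota(y\,\cdot)-\omega_\iota(\cdot\,y)\|\to0$ for all $y\in\fQ$.
\end{enumerate}
\end{lem}

\begin{proof}
By Haagerup's criterion, a non-injective finite algebra has a summand containing
unitaries with $\|\sum_{i=1}^nu_i\otimes\overline{u_i}\|<n$. The products of
these unitaries of a fixed large length give (1) for that summand. We shall also
use the fact that a corner $q\fM q$ is injective only if the summand of $\fM$
generated by $q$ is injective.

Suppose that $\fM$ is semifinite. Let $q$ be a finite projection which is the
support of a vector state. Then $q\fM q$ is not injective. Let $\fQ=p\fM p$ be a
summand of it satisfying (1), and let $\tau$ be a normal tracial state on $\fQ$.
Since $\fQ$ has a separating vector on $p\cH$, the state
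$\omega(x)=\tau(pxp)$ is a vector state \cite[Theorem~7.2.3]{KR}. The constant
net $\omega$ satisfies (2).

Suppose that $\fM$ is of type III. We use Takesaki duality
\cite[Chapters X and XII]{Tak}. The continuous core $\fC$ of $\fM$ is
semifinite, and it is the fixed point algebra of an action of $\bR$ on
$\fM\botimes\cB(L^2(\bR))\cong\fM$. In turn, $\fM$ is isomorphic to the fixed
point algebra of the dual action on $\fC$. Averaging with an invariant mean
gives conditional expectations onto both fixed point algebras. So $\fC$ is not
injective, and we may regard it as the range of a conditional expectation $E_0$
on $\fM$. Choose a finite corner $\fQ=p\fC p$ satisfying (1), with a tracial
state $\tau$. The state $\omega(x)=\tau(pE_0(x)p)$ satisfies
$\omega(yx)=\omega(xy)$ for $y\in\fQ$ and $x\in\fM$. Approximate $\omega$
weak-$*$ by normal states. Their commutators with elements of $\fQ$ tend to $0$
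weakly in $\fM_*$, and so in norm after passing to convex combinations. These
normal states are vector states because $\fM'$ is properly infinite.
\end{proof}

\begin{prop}\label{P:three}
If $\fM$ is not injective, then $\kappa\ge3$.
\end{prop}

\begin{proof}
Fix $c\ge3$, put $\ep=c^{-3}$, and let $\theta=(\ep/3)^4$. Take
$u_1,\dots,u_n$ from Lemma~\ref{L:corner}, and write $u_i=a_i+b_i$ as in
Lemma~\ref{L:rowcol} with $M=\theta n$. Define
\[
 Z=n^{-1/2}\sum u_i\otimes\gamma_i=Z_1+Z_2,
\]
where $Z_1$ and $Z_2$ are formed in the same way from the $a_i$ and the $b_i$.
By \eqref{E:cliff}, both $Z_1^*(h\otimes I)$ and $Z_2(h\otimes I)$ have norm at
most $\sqrt{2\theta}\,\|h\|$ for $h\in\cH$. Let $P$ be the spectral projection
of $|Z_2|$ for $[0,\theta^{1/4}]$.

Let $\xi$ be a unit vector, and put $W_0=\xi\otimes I$ and $V_0=Z^*W_0$. Then
$\|V_0\|\le\sqrt2$ by \eqref{E:cliff}. Every contraction $x\in\fN$ commutes with
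$Z^*$, so
\[
 \|P^\perp xW_0\|\le\theta^{-1/4}\sqrt{2\theta}\le\ep,\qquad
 \|PxV_0\|\le\sqrt{2\theta}+\theta^{1/4}\le\ep .
\]
Put $W=PW_0$ and $V=P^\perp V_0$. These differ from $W_0$ and $V_0$ by at most
$\ep$. Hence $\|P^\perp xW\|$ and $\|V^*xP\|$ are at most $2\ep$, and
$\|V^*xW\|\le3\ep$. Define
\[
 G=(I+c^2WW^*)^{-1/2}P+c\,(I+c^2VV^*)^{1/2}P^\perp .
\]
Its spectrum lies in $[(2c)^{-1},1]$ on the range of $P$, and in $[c,2c^2]$ on
the range of $P^\perp$. So three of the four blocks of $GxG^{-1}$ have norm at
most $2c$. The remaining block $P^\perp GxG^{-1}P$ has the same norm as
\[
 c\begin{bmatrix}P^\perp xP&cP^\perp xW\\ cV^*xP&c^2V^*xW\end{bmatrix},
\]
which is also at most $2c$. Thus $\|GxG^{-1}\|\le4c$. In addition,
\[
 \|GW_0\|\le c^{-1}+2c^2\ep=3c^{-1},\qquad
 \|G^{-1}V_0\|\le c^{-2}+2c\ep=3c^{-2}.
\]
Lemma~\ref{L:exp} yields a positive invertible $D\in\fM\otimes\cB(\cK)$ with
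\begin{equation}\label{E:small}
 \|D^{-1/2}V_0\|\,\|D^{1/2}W_0\|\le9(4c)^\kappa c^{-3},
\end{equation}
and with $\|D\|$ bounded independently of $\xi$.

Now let $\xi$ run through vectors representing the states $\omega_\iota$. Put
$\phi=\omega_\iota\otimes\tr$, where $\tr$ is the normalized trace, so that
$\phi(Y)=\tr(W_0^*YW_0)$. Write $Z=U|Z|$ with $U$ a unitary of the finite
algebra $\fQ\otimes\cB(\cK)$. By the Cauchy--Schwarz inequality,
\[
 |\phi(ZU^*)|^2\le\phi(ZD^{-1}Z^*)\,\phi(UDU^*).
\]
The first factor is at most $\|D^{-1/2}V_0\|^2$. By Lemma~\ref{L:corner}(2) and
the bound on $\|D\|$, the second is $\phi(D)+o(1)$, and
$\phi(D)\le\|D^{1/2}W_0\|^2$. The left side converges to $\|Z\|_1^2$, where the
norm is taken with respect to $\tau\otimes\tr$.

The trace $\tr(\gamma_i\gamma_j\gamma_k\gamma_l)$ vanishes unless the indices
agree in pairs. So $\|Z\|_2=1$ and $\|Z\|_4^4\le3$. H\"older's inequality gives
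$\|Z\|_1\ge3^{-1/2}$. Together with \eqref{E:small}, this shows that
$3^{-1/2}\le9(4c)^\kappa c^{-3}$ for all $c\ge3$. Therefore $\kappa\ge3$.
\end{proof}

Propositions~\ref{P:two} and~\ref{P:three} complete the proof of
Theorem~\ref{T:exact}. In particular, on an infinite dimensional space, the
scalars and every masa have complete distance constant exactly $2$. Our lower
bounds use multiplicity, and they leave open a problem studied for small
matrices in \cite{DO}.

\begin{ques}
What is the distance constant of the diagonal masa on $\ell^2$?
\end{ques}

\end{document}
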